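\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,times,cite}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{condition}[theorem]{Condition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\step}[1]{\par\medskip\noindent\underline{#1:}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title{Decay of Ground-State Correlations of Interacting Fermions in Strongly Disordered Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
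\maketitle

\begin{abstract}
We prove ground-state localization for interacting lattice fermions at strong disorder, in every dimension and at positive density. The only randomness is an i.i.d.\ on-site potential. For every sufficiently small finite-range perturbation, such as constant hopping plus nearest-neighbor repulsion, the infinite-volume ground state is almost surely unique. Its truncated correlations and the influence of boundary conditions decay like a stretched exponential. The same holds for spins $1/2$ in a strong random field, in particular for the Heisenberg model. Nothing is assumed about level statistics: the required bound on many-body gaps is part of the result. It is obtained by continuing level spacings analytically in the potential, from a point at infinity where the system decouples.
\end{abstract}

\section{Introduction}

Whether an Anderson insulator survives interactions between its particles is an old question \cite{FA,BAA}. For quasi-free fermions, the decay of many-point correlations was derived from one-particle localization by Sims and Warzel \cite{SW} in one dimension, and by Aza, Bru and de Siqueira Pedra \cite{ABP} in any dimension and at complex times. The latter work is intended as a preparation for the study of weakly interacting fermions. For such systems, at positive density in a random potential, two basic questions are (a) whether the ground state is unique, and (b) whether its correlations decay. There is no spectral gap, so the stability theory of gapped phases does not apply.

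The rigorous results known to us concern other situations. They treat a fixed number of particles \cite{AW,CS}, the $XY$ chain \cite{KP}, or the bottom of the spectrum of the ferromagnetic $XXZ$ chain \cite{EK}. Ground-state localization in any dimension is known for the Ising model in a random transverse field \cite{CKP}, through a positive path measure which general fermion systems lack. Closest to our subject is the work of Mastropietro \cite{Ma}, who proved exponential decay of the zero-temperature two-point function of interacting fermions in one dimension, for a \emph{quasi-periodic} potential under Diophantine conditions. For a random spin chain, Imbrie \cite{Im} obtained localization of all eigenstates under an unproven hypothesis of limited level attraction; see \cite{DGHP} for an unconditional result on transport. In higher dimensions, localization of all eigenstates is not expected \cite{Hu}. The existence of covariant disordered ground states was shown in \cite{RS}.

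We answer (a) and (b) affirmatively at strong disorder, in every dimension and for every fixed finite-range interaction. See Theorem \ref{main} and Corollary \ref{cor}.

The difficulty lies in the rare regions where the potential is close to the Fermi level. There the interaction is not a perturbation. Such a region could have two almost degenerate ground states with the same density profile, which Wegner's argument does not separate, and these doublets could order over long distances. We surround each region by a wall of non-resonant sites and let the potential on the wall become complex. At infinite potential the region splits into smaller independent ones. Logarithms of inverse level spacings are superharmonic on the spectral curve, so bounds on them can be transported from infinity back to the physical potential (Sections \ref{secprob} and \ref{app}). The complex spectrum is controlled by the normal forms of Section \ref{secnf}.

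Several ingredients are adapted from earlier work. Hierarchies of rare regions go back to \cite{FS,FI}. Discriminants and Cartan-type estimates were used for one-particle level spacings in \cite{IM,DE}. Our perturbation step is in the spirit of \cite{BHM}, Lemma \ref{decay} uses the hole-filling trick \cite{Wi}, and Lemma \ref{sw} is a version of the Schrieffer--Wolff expansion of \cite{BDL,ADHH}.

\section{Decay of Ground-State Correlation Functionals}

\subsection{Setup of the Problem and Main Results}

\step{(i)} Fix $d,r_0\in\mathbb N$. On $\mathbb Z^d$ we use the distance $|x-y|\doteq\lceil\|x-y\|_\infty/r_0\rceil$. Diameters, balls $B_r(x)$ and closed $r$-neighborhoods $S^r$ refer to it. Sites at distance one are adjacent, and this defines connected sets.

\step{(ii)} Let $\U$ be the CAR algebra generated by $\{a_x\}_{x\in\mathbb Z^d}$, let $\U_S$ be the subalgebra of a set $S$, and put $n_x\doteq a_x^*a_x$. Alternatively, $\U$ is the algebra of spins $1/2$, $n_x\doteq(1+\sigma_x^3)/2$, and every operator counts as even. The eigenvalues of a self-adjoint operator $K$ on the Hilbert space of a finite set are $E_0(K)\le E_1(K)\le\dots$, repeated according to multiplicity, and $\gap(K)\doteq E_1(K)-E_0(K)$.

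\step{(iii)} The random potential includes the chemical potential and satisfies the following assumption.

\begin{condition}\label{cond}
The variables $v_x$, $x\in\mathbb Z^d$, are i.i.d. Their density $\mathsf f$ has bounded variation, is supported on an interval contained in $[-1,1]$, and is bounded away from zero on this interval.
\end{condition}

\step{(iv)} Let $\Phi_Z=\Phi_Z^*\in\U_Z$ be deterministic even operators with $\|\Phi_Z\|\le1$, indexed by the nonempty sets of diameter at most one. For finite $\Lambda\subset\mathbb Z^d$ and $\lambda\in\mathbb R$,
\begin{equation}\label{H}
H\doteq H^{\Lambda}\doteq\sum_{x\in\Lambda}v_xn_x+\lambda\sum_{Z\subset\Lambda}\Phi_Z .
\end{equation}
The main examples are the interacting Anderson model, with nearest-neighbor terms $-t(a_x^*a_y+a_y^*a_x)+Vn_xn_y$, and the random-field Heisenberg model. We require neither translation invariance nor conservation of the particle number. The infinite-volume dynamics is denoted by $\tau$.

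\step{(v)} A state $\rho$ is a \emph{ground state in} a finite set $S$ if $\rho(A^*[H^\Lambda,A])\ge0$ for all $A\in\U_S$, where $\Lambda\supset S^1$. This holds for the ground states of any Hamiltonian that differs from (\ref{H}) only by even terms supported outside $S$. A \emph{ground state} is a ground state in every finite set.

\begin{theorem}\label{main}
There is $\epsilon=\epsilon(d)\in(0,1)$ with the following property. Assume Condition \ref{cond} and let $\nu>0$. There are $\lambda_0,C_\nu>0$, depending only on $d,r_0,\mathsf f,\nu$, such that for all $\Phi$ and all $|\lambda|\le\lambda_0$:
\begin{enumerate}
\item[(1)] For every finite nonempty $\Lambda$ and all $t\ge1$,
\[
\mathbb P\left[\gap(H^\Lambda)<\ee^{-t}\right]\le C_\nu|\Lambda|\,t^{-\nu}.
\]
\item[(2)] Almost surely, there is exactly one ground state $\rho$.
\item[(3)] There are random radii $\xi_x$ with $\mathbb P[\xi_x>r]\le C_\nu r^{-\nu}$ such that, almost surely, for all $x\in\mathbb Z^d$, all integers $r\ge\xi_x$ and every ground state $\rho'$ in $B_{2r}(x)$,
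\[
|\rho'(AA')-\rho(A)\rho'(A')|\le\ee^{-r^\epsilon}\|A\|\|A'\|,\qquad A\in\U_{B_r(x)},\ A'\in\U_{\mathbb Z^d\setminus B_{2r}(x)}.
\]
\end{enumerate}
\end{theorem}

Taking $\rho'=\rho$ in (3) gives the decay of correlations. Taking $A'=1$ gives the decay of the influence of arbitrary boundary conditions.

\begin{proof}
Section \ref{seccells} defines scales $L_k=L_0^{\alpha^k}$, an exponent $\zeta$ and, for each finite $\Lambda$, random sets $\R_k\subset\Lambda$. By Proposition \ref{prob}, with $p$ large,
\begin{equation}\label{rare}
\mathbb P[\R_k\ne\emptyset]\le|\Lambda|L_{k+1}^{-\nu-d-1},\qquad k\ge2 .
\end{equation}
For (1) we may assume $t\ge L_2$ and $|\Lambda|\le t^\nu$. Choose $k$ with $L_k\le t<L_{k+1}$ and combine (\ref{rare}) with Corollary \ref{clean}.

For an integer $r\ge L_2$, take $\Lambda=B_{3r}(x)$ and $L_k\le r<L_{k+1}$. Call $r$ good if $\R_k=\emptyset$, and let $\xi_x$ be the least integer from which on all radii are good. Its tail bound follows from (\ref{rare}). Ground states exist by compactness. By (\ref{local}), any two of them differ on $\U_{B_r(x)}$ by at most $8\exp(-L_k^\zeta/4)$ when $r\ge\xi_x$, which gives (2). Applying (\ref{local}) to both $\rho$ and $\rho'$ gives (3), with $\epsilon=\zeta/(2\alpha)$.
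\end{proof}

The next statement concerns the quantities studied in \cite{SW,ABP}. For a finite set $\mathcal X$ let $\ell(\mathcal X)\doteq\max_{x\in\mathcal X}\min_{y\in\mathcal X\setminus\{x\}}|x-y|$ be its splitting width.

\begin{corollary}\label{cor}
Under the assumptions of Theorem \ref{main} there are $C,c>0$ such that, almost surely, for integers $r\ge\xi_x$, $A\in\U_{B_r(x)}$ and $A'\in\U_{\mathbb Z^d\setminus B_{4r}(x)}$,
\[
|\rho(A'\tau_z(A))-\rho(A')\rho(A)|\le C\ee^{-cr^\epsilon}\|A\|\|A'\|,\qquad \im z\ge0,\ |z|\le cr .
\]
If $\mathrm B_1,\dots,\mathrm B_{2N}$ are on-site Majorana operators at distinct sites forming a set $\mathcal X$, then, uniformly in $N$,
\[
\mathbb E\,|\rho(\mathrm B_1\cdots\mathrm B_{2N})|\le C\,\ell(\mathcal X)^{-\nu}.
\]
\end{corollary}

\begin{proof}
For real $|z|\le cr$, the Lieb--Robinson bound \cite{NSY} approximates $\tau_z(A)$ in $\U_{B_{2r}(x)}$ up to $C\ee^{-cr}\|A\|$, so Theorem \ref{main} (3) applies. The function $z\mapsto\rho(A'\tau_z(A))$ extends holomorphically to the upper half-plane, where it is bounded by $\|A\|\|A'\|$ \cite[Proposition 5.3.19]{BR}. On the half-disc $|z|\le cr$, the segment $[-cr,cr]$ has harmonic measure at least $1/2$. The first bound thus follows from the two-constants theorem. For the second, apply Theorem \ref{main} (3) at the most isolated site, and note that $\rho$ is even by uniqueness.
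\end{proof}

Two comments delimit the scope of these results.
\begin{itemize}
\item Unlike the bounds of \cite{SW,ABP}, they hold in the presence of an extensive interaction. They require strong disorder and zero temperature, however, and are not uniform in real time. We do not prove that $\epsilon=1$ is possible, or that $\xi_x$ has exponential tails.
\item Fermions with spin are covered, after relabeling the lattice, if each spin component has its own independent potential. Some such assumption is necessary. With a spin-independent potential, on-site repulsion and no hopping, singly occupied sites make the ground state degenerate.
\end{itemize}

\subsection{Scales and Cells}\label{seccells}

\step{(i)} Let $C_1=C_1(d)\ge1$ be the exponent of Lemma \ref{kam}, $\zeta\doteq((4d+16)C_1)^{-1}$ and $\theta\doteq\zeta/20$. We choose, in this order, $\alpha$ large depending on $d$, then $p$ large depending on $d,\nu$, then $L_0$ large, and finally $\lambda_0$ small. Put
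\[
L_k\doteq L_0^{\alpha^k},\quad R_k\doteq L_k^{1/(2d+8)},\quad \ve_k\doteq\exp(-L_k^\zeta),\quad \beta_k\doteq\exp(L_k^{\zeta/2}),\quad \delta\doteq L_1^{-d-1}.
\]
From now on, $C$ and $c$ denote positive constants depending only on $d,r_0,\mathsf f,p$. We use without comment that, for each such constant and all $k\geq0$,
\[
L_{k+1}^C\le\beta_k,\qquad \beta_k^C\le\ve_k^{-1},\qquad \ve_k^{-C}\le\beta_{k+1}.
\]

\step{(ii)} Fix a finite set $\Lambda$. All sets and neighborhoods are taken inside it. Divide the support of $\mathsf f$ into intervals with lengths in $[\delta,2\delta]$, and let the $\sigma$-algebra $\mathfrak F_0$ record the interval of each $v_x$. A site is \emph{resonant} if its interval meets $(-\delta,\delta)$. This has probability at most $C\delta$. Put $(q_x,u_x)\doteq(1-n_x,-v_x)$ if $x$ is non-resonant and $v_x<0$, and $(q_x,u_x)\doteq(n_x,v_x)$ otherwise. Up to a constant, which we drop,
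\[
H=\sum_xu_xq_x+\lambda\sum_Z\Phi_Z ,
\]
and $u_x\ge\delta$ at non-resonant sites.

\step{(iii)} Let $P=|\psi\rangle\langle\psi|$ be an even minimal projection of $\U_S$. For even $O$ one has $POP=\mathsf c(O)P$, with $\mathsf c(O)$ even and supported outside $S$. We call $\mathsf c$ the \emph{compression} by $P$. With $a$ running over the occupation basis of $S$,
\begin{equation}\label{kraus}
\mathsf c(O)=\sum_aM_a^*OM_a,\qquad M_a\doteq|\psi\rangle\langle a|\in\U_S,\qquad\sum_aM_a^*M_a=1 .
\end{equation}
To \emph{freeze} sites in a configuration $\eta$ means to delete their potential terms and to compress by the projection on $\{q_x=\eta_x\}$. Freezing $\Lambda\setminus Y$ turns $H$ into $H_Y^\eta\in\U_Y$, where we discard the constants coming from sets $Z$ disjoint from $Y$. We write $H_Y\doteq H_Y^0$ and $|\eta|\doteq\sum_x\eta_x$.

\step{(iv)} Let $\R_0$ be the set of resonant sites. The \emph{cores} of level $k$ are the $10L_k$-clusters of $\R_k$, that is, its classes under chains with steps of length at most $10L_k$. Each core $X$ has a \emph{cell} $Q$. For $k=0$, $Q\doteq X$. For $k\ge1$, $Q$ is the union of $X^{L_k}$ and of all cells of lower level at distance at most one from $X^{L_k}$. A cell is \emph{light} if $k\ge1$ and $|X|\le L_{k-1}$.

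Each cell is declared \emph{inert} or \emph{active}, and $\R_{k+1}$ is the union of the cores of the active cells of level $k$. The rule is given in Section \ref{secfun}. Until then we only need that
\begin{equation}\label{inert}
\text{an inert cell $Q$ of level $k$ is light and satisfies }\gap(H_Q)\ge\beta_k^{-1}.
\end{equation}
The following facts are immediate by induction. A cell of level less than $k$ lies in an inert cell of level less than $k$ or in an active cell of level $k-1$. Hence $X^{L_k}\subset Q\subset X^{2L_k}$ for $k\ge1$, and a light cell has diameter at most $L_k^2$ and at most $L_k^{d+1}$ sites. Any two cells are nested or at distance at least two. Every resonant site outside $\R_k$ lies in the core of an inert cell of level less than $k$.

\section{Normal Forms Away from the Active Cells}\label{secnf}

This section is deterministic. Since potentials will be complex, operators need not be self-adjoint. We write $\re O\doteq(O+O^*)/2$.

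\subsection{Decay Estimates and the Perturbation Step}

Let $Y\subset\Lambda$ be partitioned into \emph{blocks} $i$ of diameter at most $R$, each carrying an even minimal projection $P_i\in\U_i$ and an even operator $d_i\in\U_i$. For a set $S$, let $[S]$ be the union of the blocks meeting $S$. Let $P_S$ and $D_S$ be the product of the $P_i$ and the sum of the $d_i$ over these blocks, and put $D_x\doteq D_{B_R(x)}$. We call
\[
N=\sum_id_i+\sum_{x\in Y}c_xq_x+\sum_{x\in Y}h_x
\]
a \emph{normal form} of range $R$ and gap $g$ if:
\begin{enumerate}
\item[(N1)] $g(1-P_i)\le d_i\le g^{-1}(1-P_i)$.
\item[(N2)] $\re c_x\ge0$, and $c_x=0$ unless $\{x\}$ is a block with projection $1-q_x$.
\item[(N3)] $h_x\in\U_{[B_R(x)]}$ is even, $\re h_x\ge0$, and $|\langle\phi,h_x\psi\rangle|\le R\|D_x^{1/2}\phi\|\|D_x^{1/2}\psi\|$ for all vectors $\phi,\psi$.
\end{enumerate}
The numbers $c_x$ may be arbitrarily large. Every term is annihilated on both sides by the product of the projections of its blocks, and $\re N\ge D_Y$. If $S$ is a union of blocks, $N_S$ is the normal form on $S$ made of the terms located in $S$, where $h_x$ is located in $[B_R(x)]$. Ranges are always assumed to be large, depending on $d,r_0$.

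\begin{lemma}\label{decay}
Let $S\subset Y$, $r\ge R^{d+3}$ and $S_j\doteq[S^{10jR}]$. Let $\mathsf c_j$ be the compression by $P_{Y\setminus S_j}$. The bound
\[
\omega(D_{Y\setminus[S^r]})\le a+\ee^{-r/R^{d+3}}\omega(D_Y)
\]
holds in each of the following cases.
\begin{enumerate}
\item[(a)] All terms of $N$ are self-adjoint, $a\ge0$, and $\omega$ is a state with $\omega(N-\mathsf c_j(N))\le a$ for all $j\ge1$.
\item[(b)] $a=0$ and $\omega=\langle\psi,\cdot\,\psi\rangle$, where $N\psi$ lies in the range of $P_{Y\setminus[S]}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $y_j\doteq\omega(D_{Y\setminus S_j})$ and fix $j\ge1$. Call $h_x$ crossing if $[B_R(x)]$ meets both $S_j$ and its complement. This set then lies in $S_{j+1}\setminus S_{j-1}$. Hence the sum of $R\,\omega(D_x)$ over the crossing terms is at most $M(y_{j-1}-y_{j+1})$, with $M=CR^{d+1}$. We claim that
\begin{equation}\label{hole}
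y_j\le a+M(y_{j-1}-y_{j+1}).
\end{equation}
In case (a), $\mathsf c_j$ fixes the terms inside $S_j$ and kills those outside, while $h_x-\mathsf c_j(h_x)\ge-RD_x$. This gives (\ref{hole}).

In case (b), put $\Pi\doteq1-P_{Y\setminus S_j}$, so that $\re\langle\Pi\psi,N\psi\rangle=0$. The terms inside $S_j$ commute with $\Pi$ and contribute nonnegatively. Each term $O$ outside satisfies $\Pi O=O$, and together they contribute at least $y_j$. A crossing term contributes at least $-R\,\omega(D_x)$, since $\Pi$ commutes with $D_x$. Again (\ref{hole}) follows.

Since $y_{j+1}\le y_j$, we obtain $y_{j+1}-a\le\frac M{M+1}(y_{j-1}-a)$. Iterate this $\lfloor r/(20R)\rfloor$ times.
\end{proof}

A \emph{circuit} of range $R$ is a product $T$ of even invertible local operators, called gates, such that conjugating $\U_Z$ by $T^{\pm1}$ involves only gates supported in $Z^R$. We call a construction \emph{$R$-regular} if it has three properties.
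\begin{enumerate}
\item[(R1)] The block and the terms attached to $x$, and the gates containing $x$ with their order, are determined by the data in $B_R(x)$.
\item[(R2)] Holomorphic dependence on a parameter is preserved. The blocks, the $P_i$ and the $d_i$ do not depend on the parameter.
\item[(R3)] Self-adjoint terms produce self-adjoint terms, real constants and unitary gates.
\end{enumerate}

\begin{lemma}\label{kam}
There are $C_1=C_1(d)$ and $C$ with the following property. Let $N$ be a normal form of range $\ell\in\mathbb N$ and gap $g\le1$. Let $O_x\in\U_{B_\ell(x)}$ be even, with $\|O_x\|\le\ve\le(g/\ell)^C$, and put $R\doteq\ell^{C_1}$. An $R$-regular construction gives a circuit $T$ of range $R$ with
\[
T^{-1}\Big(N+\sum_xO_x\Big)T=e+N'+\sum_xO_x' .
\]
Here $e\in\mathbb C$, $N'$ is a normal form of range $R$ and gap $g/2$, and $O'_x\in\U_{B_R(x)}$ is even with $\|O_x'\|\le\ee^{-\ell}$. Moreover, $\|T^{-1}AT\|\le\exp(\ve^{1/2}|Z|)\|A\|$ for $A\in\U_Z$.
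\end{lemma}

\begin{proof}
Put $\ell'\doteq\ell^{d+5}$. Below, $M_1$ and $M$ are fixed powers of $\ell/g$.

\step{Step 1} Let $F\in\U_S$ be even, where $S$ has diameter at most $2\ell\ell'$. Put $r\doteq4\ell^{d+4}$, $S'\doteq[S^{r+6\ell}]$, $S''\doteq[S^{r+11\ell}]$ and $P\doteq P_{S'}$. On the range of $1-P$, the operator $N_{S'}$ has an inverse of norm at most $1/g$. Define
\[
G\doteq PF(1-P)N_{S'}^{-1}-N_{S'}^{-1}(1-P)FP .
\]
If $PFP=fP$, then
\[
F+[N,G]=f+(1-P)(F-f)(1-P)+\sum_x[h_x,G],
\]
where the sum runs over the terms crossing the boundary of $S'$. These are located in $S''\setminus[S^r]$. Apply Lemma \ref{decay} (b) to $N_{S'}$ and to the vectors in the range of $GP$. Together with (N3), it shows that $[h_x,G]P_{S''}=h_xGP_{S''}$ has norm at most $\ee^{-2\ell}(\ell/g)^C\|F\|$. The adjoint normal form gives the same bound for $P_{S''}[h_x,G]$. Consequently,
\begin{equation}\label{hom}
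F+[N,G]=f+V+V',\qquad V,V'\in\U_{S''},\qquad VP_{S''}=P_{S''}V=0,
\end{equation}
and $\|G\|$, $\|[N,G]\|$, $\|V\|$, $\ee^{2\ell}\|V'\|$ are at most $M_1\|F\|$. These bounds do not involve the $c_x$. The diameter of $S''$ exceeds that of $S$ by at most $\ell'/2$.

\step{Step 2} We construct generators $G_{n,y}$, for $1\le n\le\ell$ and $y\in\mathbb Z^d$, such that $G_{n,y}$ and $[N,G_{n,y}]$ have supports of diameter at most $(2n-1)\ell'$ near $y$. Let $T(z)$ be the product of the gates $\exp(z^nG_{n,y})$, ordered first by $n$ and then by the class of $y$ modulo $4r_0\ell\ell'$. Gates with the same $n$ and the same class have disjoint supports. The range of $T(z)$ is therefore at most a power of $\ell$ depending only on $d$.

Conjugating gate by gate expands $T(z)^{-1}(N+z\sum O_x)T(z)-N$ into nested commutators
\[
[\cdots[A_1,A_2],\dots,A_j],\qquad j\ge1,
\]
with coefficients in $[0,1]$. Here $A_1$ is some $zO_x$ or $z^n[N,G_{n,y}]$, and the other entries are of the form $z^nG_{n,y}$. Enlarging $M_1$, we may assume that at most $M_1^j$ commutators with $j$ entries reach a given cube of diameter $2\ell\ell'$.

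For $n\le\ell$ the coefficient of $z^n$ is $\sum_y[N,G_{n,y}]+F_n$. We have $F_1=\sum O_x$, and for $n\ge2$ the operator $F_n$ consists of commutators with $j\ge2$ entries of lower order. Its terms thus have diameter at most $(2n-\frac32)\ell'$. Group them into operators $F_{n,y}$ according to the lowest corner $y$ of the smallest box containing their support, and define $G_{n,y}$ by Step 1.

We claim that the four norms listed after (\ref{hom}) are at most $\ve^nM^{2n-1}$ at order $n$, where $M\doteq8M_1^3$. Indeed, by induction, a commutator of order $n$ with $j\ge2$ entries has norm at most $2^j\ve^nM^{2n-j}$. Hence $\|F_{n,y}\|\le8M_1^2\ve^nM^{2n-2}$, and this also holds for $n=1$. The claim follows from Step 1. The same estimate bounds the commutators of order $n>\ell$.

\step{Step 3} Take $T\doteq T(1)$ and attach each term to the lexicographically first site of its support. The terms $V'$ and the orders $n>\ell$ form the $O'_x$, and the scalars form $e$. The terms $V$ form operators $V_x\in\U_{B_{R'}(x)}$, where $R'$ is a power of $\ell$ depending only on $d$. They satisfy $\|V_x\|\le g\ve^{1/2}$ and are annihilated on both sides by $P_{B_{R'}(x)}$. Put
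\[
h_x'\doteq h_x+V_x+\ve^{1/2}D_{B_{R'}(x)},\qquad d_i'\doteq(1-\ve^{1/2}m_i)d_i ,
\]
where $m_i$ counts the $x\in Y$ such that $B_{R'}(x)$ meets $i$. This defines $N'$. Choose $C_1$ so that $R$ exceeds all the ranges that occurred. Regularity is visible in each step, and the last assertion follows from the bounds on the generators.
\end{proof}

\subsection{Absorption of the Inert Cells}

An \emph{input} on $Y\subset\Lambda$ is an operator
\[
K=\sum_{x\in Y}u_x'q_x+\sum_{Z\subset Y\text{ connected}}\Psi_Z,\qquad u'_x\in\mathbb C,\quad \Psi_Z\in\U_Z\text{ even},\quad\|\Psi_Z\|\le\ve_0^{2|Z|}.
\]
It is called self-adjoint if all its terms are. It \emph{agrees with $H$} on a cell $Q$ if $Q\subset Y$, $u'=u$ on $Q$, and $\Psi_Z=\lambda\Phi_Z$ whenever $Z^1\subset Q$. It is \emph{$k$-admissible} if it agrees with $H$ on every inert cell of level less than $k$ that meets $Y$, and $\re u'_x\ge\delta/2$ outside the cores of these cells. Omitting the terms with $|Z|>L_k^\zeta$ gives an operator $K^{(k)}$.

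\begin{proposition}\label{nf}
An $R_k$-regular construction assigns to each $k$-admissible input a circuit $T$ of range $R_k$ and a normal form $N$ of range $R_k$ and gap $\beta_k^{-1}$, such that
\[
T^{-1}K^{(k)}T=e+N+\sum_xO_x,\qquad O_x\in\U_{B_{R_k}(x)}\text{ even},\quad\|O_x\|\le\ve_k .
\]
Moreover,
\begin{equation}\label{conj}
\|T^{-1}AT\|\le2^{|Z|}\|A\|\quad(A\in\U_Z),\qquad\|T^{-1}KT-e-N\|\le2|Y|\ve_k .
\end{equation}
\end{proposition}

\begin{proof}
The second bound in (\ref{conj}) follows from the first, since at most $C^n$ connected sets of size $n$ contain a given site. For $k=0$ take one-site blocks, $T=1$, $d_x=\delta q_x/2$, $c_x=u_x'-\delta/2$ and $h_x=0$. Assume the assertion for $k$, and write $R\doteq R_k$.

\step{Step 1} We first derive estimates near cores of level $k\ge1$. Let $X$ be a union of such cores and $Q$ the union of their cells. Let $K$ agree with $H$ on these cells. Suppose that the input $K^\circ$, obtained by setting $u'=1$ on $X$, is $k$-admissible, and let $T,e,N$ belong to $K^\circ$. Put
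\[
J\doteq T^{-1}(K-K^\circ)T\in\U_{X^R},\qquad S'\doteq[X^{L_k/4}],\qquad S''\doteq[X^{L_k/2}],\qquad A\doteq N_{S''}+J .
\]
By (R1), $A$ is the same as for $K=H_Q$. In particular, its terms are self-adjoint and independent of the data outside $Q$.

Apply Lemma \ref{decay} (a) to $N_{S''}$, with $S=X^R$ and $r=L_k/5$. Its hypothesis holds for every state with $a=\omega(A)-E_0(A)$, because $N_{S''}-\mathsf c_j(N_{S''})=A-\mathsf c_j(A)\le A-E_0(A)$. Since $r/R^{d+3}\ge L_k^{1/2}$, we obtain
\begin{equation}\label{collar}
D_{S''\setminus S'}\le A-E_0(A)+w,\qquad w\doteq|S''|\ve_k^2 .
\end{equation}
The terms of $N-N_{S''}$ have nonnegative real parts and avoid $S'$. Their compression by $P_{Y\setminus S''}$ is, in the self-adjoint case, at most $CR^{d+1}D_{S''\setminus S'}$. Hence
\begin{equation}\label{minmax}
\re(N+J)\ge E_0(A),\qquad E_j(N+J)\le E_0(A)+L_k\big(E_j(A)-E_0(A)+w\big),
\end{equation}
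where the second bound is for self-adjoint $K$ and follows from the min--max principle.

\step{Step 2} Let now $K$ be $(k+1)$-admissible. Setting $u'=1$ on the cores of the inert cells of level $k$ in $Y$ gives a $k$-admissible input. (There are no such cells if $k=0$.) Conjugate $K^{(k)}$ by the circuit of this input. Each of these cores $X$, with cell $Q$, contributes a term $J$. The corresponding operator $A$ is that of Step 1 for the input $H_Q$.

By (\ref{inert}), (\ref{conj}) and (\ref{minmax}), $\gap(A)\ge2\beta_k^{-2}$. Also $\|A\|\le\beta_k^2/2$, since $Q$ is light. The normalized ground state $\psi$ of $A$ has definite parity, and (\ref{collar}) gives $\|(1-P_{S''\setminus S'})\psi\|^2\le\beta_kw$. Make $S''$ a single block, with the projection $P_*$ onto $P_{S''\setminus S'}\psi$ and with
\[
d_*\doteq(1-P_*)(A-E_0(A))(1-P_*).
\]
Then $\|A-E_0(A)-d_*\|\le\ve_k^{2/3}$, so $d_*$ satisfies (N1) with $g=\beta_k^{-2}$. Since $D_{S''\setminus S'}P_*=0$, (\ref{collar}) yields
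\[
D_{S''\setminus S'}\le d_*+w(1-P_*)\le2d_* .
\]
The terms $h_x$ that are not part of $A$ therefore satisfy (N3) for the new blocks, with $2R$ in place of $R$. Replacing each $A$ by $d_*$, we obtain a normal form of gap $\beta_k^{-2}$ and range $\ell\doteq\lceil2L_{k+1}^\zeta\rceil\ge L_k^3$.

\step{Step 3} Apart from constants, the remaining terms of $T^{-1}K^{(k+1)}T$ are the $O_x$, the operators $A-E_0(A)-d_*$, and the $T^{-1}\Psi_ZT$ with $L_k^\zeta<|Z|\le L_{k+1}^\zeta$. Lemma \ref{kam} applies to them with $\ve=\ve_k^{1/2}$. All resulting ranges are at most $C\ell^{C_1}\le R_{k+1}$. The new gates multiply the bound on conjugates of elements of $\U_Z$ by at most $\exp(C\ve_k^{1/4}R_k^d|Z|)$. The product of these factors over $k$ is at most $2^{|Z|}$.
\end{proof}

\begin{corollary}\label{clean}
Suppose that $k\geq1$, $\R_k=\emptyset$ and $|\Lambda|\le\beta_k$. Then $\gap(H)\ge(2\beta_k)^{-1}$. If $\Lambda=B_{3r}(x)$ with $r\ge L_k$, there is a state $\varphi$ on $\U_{B_r(x)}$ such that, for all $\rho',A,A'$ as in Theorem \ref{main} (3),
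\begin{equation}\label{local}
|\rho'(AA')-\varphi(A)\rho'(A')|\le4\ve_k^{1/4}\|A\|\|A'\| .
\end{equation}
\end{corollary}

\begin{proof}
The input $H$ is $k$-admissible and $T$ is unitary. The gap bound follows from (\ref{conj}), $N\ge D_\Lambda$ and $NP_\Lambda=0$.

Put $R\doteq R_k$, $\omega\doteq\rho'(T\cdot T^*)$ and $S\doteq\Lambda\setminus B_{2r-R}(x)$. The operators $M_a$ of (\ref{kraus}) for $\mathsf c_j$ satisfy $TM_aT^*\in\U_{B_{2r}(x)}$. The ground-state property thus gives $\omega(\mathsf c_j(T^*HT))\ge\omega(T^*HT)$. So Lemma \ref{decay} (a) applies with $a=4|\Lambda|\ve_k$ and distance $r/2$. It shows that $\Pi\doteq TP_{B_{r+R}(x)}T^*$ satisfies $\rho'(1-\Pi)\le\ve_k^{1/2}$.

The projection $\Pi$ is even and lies in $\U_{B_{2r}(x)}$, so it commutes with $A'$. Since $T^*AT\in\U_{B_{r+R}(x)}$, we have $\Pi A\Pi=\varphi(A)\Pi$ for a state $\varphi$. Now use $|\rho'(O)-\rho'(\Pi O\Pi)|\le2\ve_k^{1/4}\|O\|$ for $O=AA'$ and $O=A'$.
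\end{proof}

In the presence of active cells we can still locate the complex spectrum.

\begin{corollary}\label{accretive}
Let $K(z)$ be a holomorphic family of inputs on $Y$. Suppose that they agree with $H$ on all cells of level at most $k$ that meet $Y$, and that $\re u_x'\ge\delta/2$ outside these cells. There are holomorphic families $e(z)$ and $T(z)$, with $T$ obeying the first bound of (\ref{conj}), such that
\[
\re T^{-1}(K-e)T\ge0 .
\]
Where $K(z)$ is self-adjoint, $T$ is unitary, $e$ is real and $0\le E_0(K)-e\le|Y|\ve_k^{1/2}$.
\end{corollary}

\begin{proof}
For $k=0$ take $T=1$ and $e=\sum_{x\in\R_0\cap Y}\min\{u_x,0\}-|Y|\ve_0$. For $k\ge1$ use (\ref{conj}) and (\ref{minmax}) with $X=\R_k\cap Y$, and replace $e$ by $e+E_0(A)-2|Y|\ve_k$. The number $E_0(A)$ does not depend on $z$.
\end{proof}

\subsection{Expansion at Infinite Potential}

For a family $F=(F_Z)$ indexed by connected sets, put $\|F\|_*\doteq\max_x\sum_{Z\ni x}\ve_0^{5(1-|Z|)}\|F_Z\|$.

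\begin{lemma}\label{sw}
There is $C_0=C_0(d,r_0)$ with the following property. Let $K=H_Y^\eta$, with arbitrary real potentials bounded by $3$. Let $\W\subset Y$ and $\N\doteq\sum_{x\in\W}q_x$. Let $m\in\mathbb N\cup\{\infty\}$ satisfy $|Y|\ee^{-m}\le1$, and put $v\doteq\min\{m,|Y|\}$. There is a holomorphic family $K_m(t)\in\U_{Y\setminus\W}$, $|t|\le(C_0v)^{-4}$, such that:
\begin{enumerate}
\item[(a)] $K_m(0)$ is $K$ with $\W$ frozen in the zero configuration. The difference $K_m(t)-K_m(0)$ is a sum of even terms $\Psi'_Z$, self-adjoint for real $t$, with $Z\cap\W\ne\emptyset$ and $\|\Psi'\|_*\le(C_0v)^2|t|$.
\item[(b)] If $s\ge(C_0v)^4$ and $E_j(K+s\N)\le E_0(K+s\N)+s/2$, then
\[
|E_j(K+s\N)-E_j(K_m(1/s))|\le|Y|\ee^{-m}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|K\|_*\le C$ because $\lambda_0$ is small. Let $G=\sum_{n\le m}t^nG_n$. For $1\le n\le m$, the coefficient of $t^n$ in $\ee^{-G}(\N+tK)\ee^G$ is $[\N,G_n]+F_n$. Here $F_1=K$, and for $n\ge2$ the operator $F_n$ consists of nested commutators of lower orders. Put, term by term,
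\[
\bar F_n\doteq\frac1{2\pi}\int_0^{2\pi}\ee^{i\phi\N}F_n\ee^{-i\phi\N}d\phi,\qquad G_n\doteq\frac i{2\pi}\int_0^{2\pi}(\pi-\phi)\,\ee^{i\phi\N}F_n\ee^{-i\phi\N}d\phi .
\]
Then $[\N,G_n]+F_n=\bar F_n$, and each term of $\bar F_n$ commutes with $\N$. All terms of $G_n$ meet $\W$. Supports up to order $m$ have at most $Cv$ sites, so $\|[F,F']\|_*\le Cv\|F\|_*\|F'\|_*$. The series $f=\sum_n\|F_n\|_*t^n$ is therefore majorized coefficientwise by $Ct+\sum_{j\ge2}(Cv)^{j-1}f^j$. This gives $\|F_n\|_*\le(Cv)^n$. Let $K_m(t)$ be the compression $\mathsf c$ of $\bar F\doteq\sum_{n\le m}t^{n-1}\bar F_n$ to $\N=0$. This proves (a).

For $m=\infty$, the operators $K+s\N$ and $s\N+\bar F$, with $t=1/s$, are unitarily equivalent. Let $m$ be finite. The $j$-fold commutator with $G$ of an operator $O$ on $Cv$ sites is bounded by $j!(Cv\|G\|_*)^j\|O\|$. Thus $\|\ee^{-G}(\N+tK)\ee^G-\N\|\le C|Y|$ for $|t|\le cv^{-2}$. By Cauchy's estimate, the equivalence holds up to an error $|Y|\ee^{-m}$ if $C_0$ is large.

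Finally, each $\bar F_Z-\mathsf c(\bar F_Z)$ vanishes on the kernel of $\sum_{x\in Z\cap\W}q_x$. Therefore $s\N+\bar F\ge K_m(t)+(s-C)\N$, and all eigenvalues of $s\N+\bar F$ below $E_0(K_m(t))+s-C$ belong to the sector $\N=0$. This proves (b).
\end{proof}

\section{Decay of the Density of Active Cells}\label{secprob}

\subsection{A Level-Spacing Functional}\label{secfun}

\step{(i)} For self-adjoint $K$, $\beta>0$ and $\sigma\in\mathbb R$, define
\[
\Xi_\beta(K)\doteq\sum_i\ee^{-\beta E_i},\qquad\Delta_\beta(K,\sigma)\doteq\sum_{i\ne j}\ee^{-\beta(E_i+E_j)}\log^+\frac1{|E_i-E_j-\sigma|},\qquad\F_\beta\doteq\Xi_\beta^2+\Delta_\beta .
\]
A hat means that $K$ is replaced by $K-E_0(K)$. Hatted quantities decrease with $\beta$. If $K$ and $K'$ are even and act on disjoint sets, then
\begin{equation}\label{tensor}
\Delta_\beta(K+K',\sigma)=\sum_{i,j}\ee^{-\beta(E_i'+E_j')}\Delta_\beta(K,\sigma-E_i'+E_j')+\Xi_{2\beta}(K)\Delta_\beta(K',\sigma).
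\end{equation}
The shift $\sigma$ is included for the sake of this identity. For random $K$, put
\[
\mathfrak m_{\beta,\kappa}(K)\doteq1+\|\hat\Xi_\beta(K)^2-1\|_p+\kappa\sup_\sigma\|\hat\Delta_\beta(K,\sigma)\|_p .
\]
By (\ref{tensor}), $\mathfrak m_{\beta,\kappa}(K+K')\le\mathfrak m_{\beta,\kappa}(K)\,\mathfrak m_{\beta,\kappa}(K')$ if $K$ and $K'$ are also independent.

\step{(ii)} Let $\mathfrak F_k$ be generated by $\mathfrak F_0$ and by the status, inert or active, of all cells of level at most $k$. A \emph{variant} of a cell $Q$ is an operator $H_Y^\eta$, where $Y\subset Q$ contains all light cells of lower level that lie in $Q$. Its number of \emph{defects} is $n\doteq|Q\setminus Y|+|\eta|$. Put $\kappa_k\doteq L_k^{-5d-9}$ and $\gamma_k\doteq L_k^{-\theta/2}$. The \emph{weight} of a cell of level $k$ is
\[
\M(Q)\doteq\max\ \ee^{-\beta_kn}\,\mathfrak m_{\beta_k,\kappa_k}(H_Y^\eta)\ \ge1 ,
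\]
with $L^p$ norms conditional on $\mathfrak F_k$. The maximum runs over all variants, except that we impose $Y=Q$ if $Q$ is light.

\step{(iii)} Let $Q$ have level $k+1$. Its \emph{constituents} are the cells of level at most $k$ in $Q$ that have not been absorbed by a later cell of level at most $k$. They are mutually non-adjacent, and each is inert or is active of level $k$. The rest of $Q$ is its \emph{wall} $\W$, which consists of non-resonant sites. Let $\M_*$ be the product of the weights of the active constituents.

We can now give the rule. Cells of level zero are active, and a cell $Q$ of level $k+1$ is inert if and only if
\[
Q\text{ is light},\qquad\gamma_{k+1}\M_*\le\tfrac14,\qquad\gap(H_Q)\ge\beta_{k+1}^{-1}.
\]
The first two conditions are $\mathfrak F_k$-measurable, and the third involves only the potentials in $Q$. Hence, given $\mathfrak F_k$, the potential vectors of the maximal light cells of level at most $k$ and the single potentials at all other sites are independent. These single potentials have the same law as given $\mathfrak F_0$. The conditional law in an inert cell does not change until the cell is absorbed.

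\step{(iv)} Let $u$ consist of $n$ independent variables whose densities have total variation at most $C/\delta$ and are supported on intervals of length at most $2\delta$. There is a measure $\mathfrak r$ on the support of $u$, of mass at most $C(n+1)/\delta$, such that
\begin{equation}\label{line}
\mathbb Ef(u)\le\int\mathfrak r(du)\int_0^{2\delta}f(u+s\chi)\,ds\qquad\text{for all }f\ge0\text{ and }1\le\|\chi\|_\infty\le2 .
\end{equation}
Indeed, the joint density satisfies $\varrho(u)=\int_0^\infty(\partial_\chi\varrho)(u-s\chi)\,ds$ in the sense of measures, so $\mathfrak r=2\sum_x|\partial_x\varrho|$ will do. The case $n=0$ is trivial.

\begin{proposition}\label{prob}
For all $x\in\Lambda$ and $k\ge1$, $\ \mathbb P[x\in\R_{k+1}]\le L_k^{-p\theta/3}$.
\end{proposition}

\begin{proof}
The proof has three steps. The second rests on Lemmas \ref{rough} and \ref{gain} below.

\step{Step 1} A cell $X$ of level zero has $\M(X)\le C^{|X|}$. To see this, consider a variant on $N$ sites, so that $\hat\Xi^2\le4^N$. We may assume $|\sigma|\le CN$. Along the line $u+s\chi$ with $\chi=(1,\frac12,\dots,2^{1-N})$, the product $\prod_{i\ne j}(E_i-E_j-\sigma)$ is a polynomial in $s$. Its degree is less than $4^N$, and its leading coefficient has modulus at least $2^{-N4^N}$. If $s_l$ are its roots, then
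\[
\hat\Delta\le C^N+\sum_l\log^+|s-s_l|^{-1},\qquad s\in[0,2\delta].
\]
Now use (\ref{line}) and $\kappa_0\delta^{-1/p}\le1$.

\step{Step 2} Let $Q$ have level $k+1$ and core $X$, and write $\gamma\doteq\gamma_{k+1}$. We show by induction on $k$ that
\begin{equation}\label{onestep}
\M(Q)\le2\ \text{ if $Q$ is inert},\qquad\mathbb E\big[1_{\{Q\text{ active}\}}\M(Q)^p\,\big|\,\mathfrak F_k\big]\le\big(5\gamma\,\ee^{2^{-k}|X|}\M_*\big)^p .
\end{equation}
If $Q$ is not light, then $|X|>L_k$ and $|Q|\le CL_{k+1}^d|X|$, so (\ref{onestep}) follows from Lemma \ref{rough}.

Let $Q$ be light. By Lemma \ref{gain}, a status of conditional probability $\varpi$ leads to a weight $\M(Q)\le1+\varpi^{-1/p}\gamma\M_*$. A gap smaller than $\beta_{k+1}^{-1}$ forces $\hat\Xi_{\beta_{k+1}}^2-1\ge\frac12$, and thus has conditional probability at most $(2\gamma\M_*)^p$. The active status therefore always has $\varpi^{1/p}\le4\gamma\M_*$, and the inert status, when possible, has $\varpi\ge\frac12$. This gives (\ref{onestep}).

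\step{Step 3} Fix a set $X$, and let $c_j$ be the number of its $10L_j$-clusters. If $X$ is the core of an active cell of level $k$, then $c_k=1$, and for $j\le k$ these clusters are cores of active cells of level $j$. Consider the product, over the $10L_j$-clusters, of $\M^p$ times the indicator of this property. Distinct cells of level $j+1$ are independent given $\mathfrak F_j$. Iterating (\ref{onestep}) and using Step 1, we find
\[
\mathbb P[X\text{ is the core of an active cell of level }k]\le(C\delta)^{|X|}\prod_{j=1}^k(5\gamma_j)^{pc_j}.
\]
The set $X$ has a spanning tree with $|X|-c_1$ edges of length at most $10L_1$, and with $c_j-c_{j+1}$ edges of length in $(10L_j,10L_{j+1}]$ for $1\le j<k$. Give these edges the weights $C\delta$ and $(5\gamma_j)^p$, respectively. The probability above is at most $(5\gamma_k)^p$ times the product of the edge weights. The total weight of all possible edges at a site is at most
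\[
C\delta L_1^d+C\sum_{j\ge1}L_{j+1}^d(5\gamma_j)^p\le\tfrac18 .
\]
There are at most $4^n$ rooted plane trees with $n$ edges. Summing over $X\ni x$ gives $\mathbb P[x\in\R_{k+1}]\le2(5\gamma_k)^p$.
\end{proof}

\subsection{A Bound for Cells of Arbitrary Size}

In the rest of this section we condition on $\mathfrak F_k$ and fix a cell $Q$ of level $k+1$. Inert cells of level at most $k$ have weight at most $2$, by the induction in (\ref{onestep}). Put $L\doteq L_{k+1}$, $b\doteq\beta_k^3$ and $b_*\doteq\beta_k^{40d}$. We begin with the case where the whole wall is frozen.

\begin{lemma}\label{frozen}
Let $H_Y^\eta$ be a variant of $Q$ with $Y\cap\W=\emptyset$, and let $n'\doteq|Q\setminus(Y\cup\W)|+|\eta|$. Then
\[
\sup_\sigma\|\hat\F_b(H_Y^\eta,\sigma)\|_p\le\kappa_k^{-1}\exp\big(C\beta_kn'+|Q|\ee^{-\beta_k}\big)\M_* .
\]
\end{lemma}

\begin{proof}
The operator is a sum of independent variants of the constituents. Each of them depends only on the $\eta_x$ adjacent to it, so they have at most $Cn'$ defects in total. We multiply their values of $\mathfrak m_{b,\kappa_k}$. A constituent with weight $\M$ and $n$ defects contributes at most $\ee^{\beta_kn}\M$. If it is inert and $n\ge1$, this is at most $\ee^{2\beta_kn}$. If it is inert and $n=0$, its gap is at least $\beta_k^{-1}$, and it contributes at most $1+\ee^{-(b-\beta_k)/\beta_k}\le1+\ee^{-\beta_k}$.
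\end{proof}

To release the wall we use the Riemann surface of ordered pairs of eigenvalues described in Section \ref{app}. For a holomorphic family with eigenvalues bounded by $a\ge2$, put
\begin{equation}\label{U}
U\doteq\log\frac{20a}{|E_i-E_j-\sigma|}\quad\text{if }i\ne j\text{ and }|\sigma|\le3a,\qquad U\doteq1\quad\text{otherwise}.
\end{equation}
Then $U\ge1$, and $U$ is an increasing limit of superharmonic functions. At self-adjoint points,
\[
\F_\beta\le\sum_{i,j}\ee^{-\beta(E_i+E_j)}U\le\log(20a)\,\F_\beta .
\]
For $s_0\ge1$, consider the disc with diameter $[-\delta/4,4s_0]$, and let $\mu$ be the uniform probability on $[s_0,2s_0]$. On $[0,2\delta]\times[s_0,2s_0]$, the Green function of this disc lies between $c\delta/s_0$ and $C\delta/s_0$. For every nonnegative harmonic function $h$ on the surface and all $w>0$, Lemma \ref{harnack} (a) gives
\begin{equation}\label{wall}
\Big\|\sum_{h\le w}U\Big\|_{L^p[0,2\delta]}\le\frac{Cs_0}\delta\int\sum_{h\le Cs_0w/\delta}U\,d\mu .
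\end{equation}

\begin{lemma}\label{rough}
Every variant $K$ of $Q$ with $n$ defects satisfies
\[
\sup_\sigma\|\hat\F_{b_*}(K,\sigma)\|_p\le\beta_k^C\exp\big(\beta_k^Cn+|Q|/\beta_k\big)\M_* .
\]
\end{lemma}

\begin{proof}
Let $K=H_Y^\eta$, $\W'\doteq\W\cap Y$, $\ell_j\doteq\lceil\beta_k^7\rceil^{2^j}$ and $s_0\doteq\ell_0^{5d}$. We raise the wall to height about $s_0$, cut the cell into pieces, and then send the wall to infinity in each piece.

\step{Step 1} For $\chi\in[1,1+1/s_0]^{\W'}$ put $K(s)\doteq K+s\sum_{x\in\W'}\chi_xq_x$. On the above disc, Corollary \ref{accretive} applies to the same family with $H_Q$ in place of $K$. The difference $K-H_Q$ consists of at most $Cn$ terms of bounded norm and support. By (\ref{conj}), after lowering $e$ by $Cn$, the harmonic function
\begin{equation}\label{h}
h\doteq\re\big(E_i+E_j-2e(s)\big)
\end{equation}
is nonnegative. For real $s$ it exceeds $E_i+E_j-2E_0$ by a number between $0$ and $w'\doteq2|Q|\ve_k^{1/2}+Cn$. Integrate (\ref{wall}) against $b_*\ee^{-b_*w}dw$. Since $b_*\ge Cbs_0/\delta$,
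\begin{equation}\label{raise}
\|\hat\F_{b_*}(K(s),\sigma)\|_{L^p[0,2\delta]}\le\frac{Cs_0}\delta\log(s_0|Q|)\,\ee^{b_*w'}\,\|\hat\F_b(K(s),\sigma)\|_{L^p(\mu)} .
\end{equation}
Insert this in (\ref{line}) for the potentials on $\W'$, and average over $\chi$. It remains to bound $\|\hat\F_b(K,\sigma)\|_p$ when these potentials have the following new law: they are independent and uniform on intervals of length between $1$ and $2$, all contained in $[s,s+3]$ for one $s\in[s_0,2s_0]$.

\step{Step 2} Call a site of $Y$ free if it lies in no light cell of level at most $k$. For $j\ge0$, let $\Gamma_j$ consist of the free sites with some coordinate in $a_j+[0,3r_0L)$ modulo $\ell_j$. By averaging, we can choose $a_j$ so that $|\Gamma_j|\le CL|Q|/\ell_j$. A connected set of non-free sites lies in one light cell, and so has diameter less than $L$. Hence each connected component of $Y\setminus\Gamma_j$ has at most $C\ell_j^d$ sites. Put $\Gamma\doteq\bigcup_j\Gamma_j$. Then $|\Gamma|\le|Q|\beta_k^{-6}$.

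Let $K^{\eta'}$ be $K$ with $\W'\cup\Gamma$ frozen in the configuration $\eta'$. The number $E_0(K^0)$ does not depend on the potentials on $\W'\cup\Gamma$. Subtract it from $K$. Then $E_0(K)\le0$ and $E_0(K^{\eta'})\ge-|\eta'|/4$, whence
\begin{equation}\label{normalize}
\hat\F_b(K,\sigma)\le\F_b(K,\sigma),\qquad\F_b(K^{\eta'},\sigma)\le\ee^{b|\eta'|/2}\hat\F_b(K^{\eta'},\sigma).
\end{equation}

We use the following consequence of (\ref{tensor}). Suppose that $\|\F_b(A,\sigma)\|_p\le\sum_lc_l\F_b(A_l,\sigma)$ for all $\sigma$, and that the same inequality holds for $\Xi_{2b}$. Then it remains true for $\F_b$ when one fixed even operator on a disjoint set is added to $A$ and to all $A_l$. We may thus work in one connected component at a time.

Freeze the sites of $\Gamma$ one by one, in decreasing order of $j$. When a site of $\Gamma_j$ is treated, its component has at most $C\ell_{j+1}^d$ sites, so Lemma \ref{site} applies with $a=\ell_j^C$. The result is a sum over the configurations on $\Gamma$, multiplied by
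\[
\exp\Big(Cb\sum_j|\Gamma_j|\log\ell_j\Big)\le\exp(|Q|/\beta_k^2).
\]

\step{Step 3} Group the components of $Y\setminus\Gamma$ into at most $1+|Q|/\ell_0$ sets $V$ with $|V|\le C\ell_0^d$. Let $K_V$ be the Hamiltonian of such a set, without additive constant. We claim that, in the $L^p$ norm over the potentials on $\W\cap V$,
\begin{equation}\label{piece}
\|\F_b(K_V,\sigma)\|_p\le s_0\sum_{\eta'\in\{0,1\}^{\W\cap V}}\ee^{-b|\eta'|}\F_b(K_V^{\eta'},\sigma).
\end{equation}
Write $K_V=K'+s\N$, with $\N=\sum_{x\in\W\cap V}q_x$ and $\|K'\|\le C|V|$, and apply Lemma \ref{sw} to $K'$ with $m=\infty$. The eigenvalues of $K_V$ up to $s_0/3$ are eigenvalues of $K_\infty(1/s)$, and
\[
\|K_\infty(2z/s_0)-K_V^0\|\le|z|/(2b),\qquad|z|\le1 .
\]
Use Lemma \ref{harnack} (c) with $\E=E_i+E_j$ and $\vartheta=1/b$, and integrate against $b\ee^{-bw}dw$ over $\mathbb R$. The pairs of such eigenvalues contribute at most $C\log(s_0)\F_b(K_V^0,\sigma)$, in $L^p$ with respect to $z\in[\frac16,\frac12]$. Change variables to $s=s_0/(2z)$ and use (\ref{line}), with $\chi=(1,\dots,1)$ and with $1$ in place of $\delta$. This costs a factor $(Cs_0|V|)^{1/p}$, so these pairs give at most half of the right side of (\ref{piece}).

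All other pairs have $E_i+E_j\ge s_0/4$, and contribute at most $\ee^{-bs_0/5}\F_1(K_V,\sigma)$. Applying Lemma \ref{site} with $\beta=1$ to every site of $\W\cap V$ gives
\[
\|\F_1(K_V,\sigma)\|_p\le s_0^{C|V|}\sum_{\eta'}\F_1(K_V^{\eta'},\sigma)\le\ee^{Cb|V|}\sum_{\eta'}\ee^{-b|\eta'|}\F_b(K_V^{\eta'},\sigma).
\]
Since $s_0$ is much larger than $|V|$, (\ref{piece}) follows. The same splitting of the spectrum gives $\Xi_{2b}(K_V)\le C\,\Xi_{2b}(K_V^0)$. Hence (\ref{piece}) can be applied to the sets $V$ one after another.

\step{Step 4} The whole wall is now frozen. Use (\ref{normalize}) and Lemma \ref{frozen}, with $n'\le n+|\Gamma|+|\eta'|$. In the sum over $\eta'$, each site of $\Gamma$ gives a factor at most $\ee^{Cb}$. Each site of $\W'\setminus\Gamma$ gives at most $1+\ee^{-b/2+C\beta_k}$. Altogether,
\[
\|\hat\F_b(K,\sigma)\|_p\le s_0\kappa_k^{-1}\exp\big(C\beta_kn+C|Q|/\beta_k^2\big)\M_* .
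\]
Multiply by the factor in (\ref{raise}) and by $(C|Q|/\delta)^{1/p}$ from (\ref{line}). The lemma follows, because $|Q|\le\beta_k^2\exp(|Q|/\beta_k^2)$.
\end{proof}

\subsection{A Gain for Light Cells}

\begin{lemma}\label{gain}
If $Q$ is light then, for all $\eta$,
\[
\mathfrak m_{\beta_{k+1},\kappa_{k+1}}(H_Q^\eta)-1\le\gamma_{k+1}\,\ee^{\beta_{k+1}|\eta|}\M_* .
\]
\end{lemma}

\begin{proof}
We have $|Q|\le L^{d+1}\le\beta_k$. For $\eta\ne0$ the assertion follows from Lemma \ref{rough}, so let $\eta=0$. Write $\hat E_i\doteq E_i-E_0$, and call a level \emph{low} if $\hat E_i\le\beta_{k+1}^{-1/2}$. Pairs of levels that are not both low contribute at most $\exp(-\beta_{k+1}^{1/2}/2)\hat\F_{b_*}$ to $\hat\F_{\beta_{k+1}}$. By Lemma \ref{rough} this has norm at most $\ve_k\M_*$, which is negligible.

For the low pairs we apply Lemma \ref{sw} to $H_Q$ and its wall, with two choices of parameters:
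\[
(m,s_0)=(\infty,L^{4d+5})\qquad\text{and}\qquad(m,s_0)=(\lceil L^\theta\rceil,L^{5\theta}).
\]
The first is exact and controls arbitrarily small spacings, at the cost of a large power of $L$. The second has finite precision, but costs only a small power.

\step{Step 1} For either choice and $|t|<200/s_0$, the operator $K_m(t)+\N$ is, up to a scalar, an input on $Q$ to which Corollary \ref{accretive} applies. Indeed, the terms $\Psi'_Z$ meet the wall, they are scalars if $|Z|=1$, and otherwise they are bounded by $\ve_0^{2|Z|}/2$.

Each expectation value $f(t)$ of $T^{-1}(K_m+\N-e)T$ is holomorphic, has nonnegative real part, and is real at $t=0$. By the Schwarz lemma, $|\im f|\le\frac16|z|\re f$ for $z\doteq s_0t/2$ in the unit disc. The same inequality therefore holds for $\E=E_i+E_j-2e$, where the $E_i$ are the eigenvalues of $K_m(t)$. Lemma \ref{harnack} (c), with $w=1/b$ and $\vartheta=w/6$, gives for the eigenvalues of $K_m(1/s)$
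\begin{equation}\label{start}
\int\sum_{\hat E_i+\hat E_j\le1/(4b)}U\,d\mu(s)\le\F_*\doteq C\log(L)\,\hat\F_b(H_{Q\setminus\W},\sigma).
\end{equation}
The variable $\F_*$ does not depend on the potentials on $\W$. By Lemma \ref{frozen}, $\|\F_*\|_p\le L^{\theta/8}\M_*$, as $\alpha$ is large.

\step{Step 2} Consider the family $H_Q+s\N$, with $h$ as in (\ref{h}), and put $w\doteq\ve_k^{1/3}$. For real $s$, low pairs have $h\le w$. The pairs on the right side of (\ref{wall}) have $\hat E_i+\hat E_j\le1/(8b)$. By Lemma \ref{sw} (b), the corresponding pairs for $K_m(1/s)$ occur in (\ref{start}).

With the first choice of $(m,s_0)$ the corresponding eigenvalues coincide, so the right side of (\ref{wall}) is at most $C\log(L)\,s_0\F_*/\delta$. By (\ref{line}), and since $1/\delta\le L^{d+1}$,
\begin{equation}\label{gainDelta}
\kappa_{k+1}\sup_\sigma\|\hat\Delta_{\beta_{k+1}}(H_Q,\sigma)\|_p\le\kappa_{k+1}L^{5d+8}\M_*=L^{-1}\M_* .
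\end{equation}

\step{Step 3} Let $k\ge1$, so that $1/\delta\le L^\theta$. Take $\sigma=0$ and the second choice of $(m,s_0)$. Among the pairs on the right side of (\ref{wall}), let $\mathcal B$ consist of those with $i\ne j$ and $|E_i-E_j|\le\ee^{-m}$. By Lemma \ref{sw} (b), the corresponding pairs in (\ref{start}) have $U\ge m/2$. The $\mu$-average of their number is thus at most $2\F_*/m$. The other pairs have $U\le2m$, and their average number is at most $\F_*$.

Let $N$ be the number of low levels of $H_Q+s\N$. Each of the $N(N-1)$ low pairs with $i\ne j$ has $U\ge\frac12\log\beta_{k+1}=\frac12L^{10\theta}$. Lemma \ref{harnack} (b) yields
\[
\|N(N-1)\|_{L^p[0,2\delta]}\le\frac{C\F_*}m+\frac{Cs_0m\F_*}{\delta L^{10\theta}}\le CL^{-\theta}\F_* .
\]
Now $N^2-1\le2N(N-1)$, and $(C|Q|/\delta)^{1/p}\le L^{\theta/8}$ as $p$ is large. Hence (\ref{line}) gives
\begin{equation}\label{gainXi}
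\|\hat\Xi_{\beta_{k+1}}(H_Q)^2-1\|_p\le\tfrac12\gamma_{k+1}\M_* .
\end{equation}
For $k=0$, (\ref{gainXi}) holds for a simpler reason. We have $\hat\Xi_{\beta_1}\le\ee^{C\beta_1|\lambda||Q|}\prod_{x\in Q}(1+\ee^{-\beta_1|u_x|})$, the $u_x$ are independent with $\|\ee^{-\beta_1|u_x|}\|_p\le(C/(\delta\beta_1))^{1/p}$, and $\lambda_0$ is small. Adding (\ref{gainDelta}) and (\ref{gainXi}) proves the lemma.
\end{proof}

\section{Appendix: Harnack-Type Inequalities on Spectral Curves}\label{app}

The eigenvalues of a holomorphic matrix family on a disc $\Omega$, and more generally the roots of a monic polynomial with holomorphic coefficients, become holomorphic functions $E_i$ on a finite branched cover of $\Omega$ \cite[\S8]{Fo}. Let $\pi:\Sigma\to\Omega$ consist of one copy of this cover for each ordered pair $(i,j)$. Sums below run over a fiber of $\pi$, with multiplicities. They are a fixed multiple of the sums over ordered pairs of eigenvalues, and this multiple cancels from all our inequalities.

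Let $\G$ denote the Green function of $\Omega$ or of $\Sigma$, with singularity $-\log|\cdot|$, and let $\G\mu$ be the potential of a measure $\mu$. Summing the Green function of $\Sigma$ over a fiber gives that of $\Omega$. Hence the lifted measure $\pi^*\mu$ has potential $(\G\mu)\circ\pi$. We use two classical facts \cite{CC}. First, every nonnegative superharmonic function is an increasing limit of potentials. Second, by the domination principle, a bounded potential $\G\mathfrak n$ that is majorized $\mathfrak n$-a.e.\ by a nonnegative superharmonic function is majorized by it everywhere.

For a segment $I\subset\Omega$ put $c_I\doteq\sup_t\|\G(t,\cdot)\|_{L^p(I)}$. Comparison with a half-plane shows that $c_I\le C$ if the length of $I$ and its distance to $\partial\Omega$ are bounded. This is the case in all our applications.

\begin{lemma}\label{harnack}
Let $U:\Sigma\to[0,\infty]$ be an increasing limit of nonnegative superharmonic functions.
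\begin{enumerate}
\item[(a)] Let $\mu$ be a probability measure on $\Omega$ with $\G\mu\le a$ everywhere and $\G\mu\ge\gamma>0$ on $I$. Let $h\ge0$ be harmonic on $\Sigma$, and let $w>0$. Then
\[
\Big\|\sum_{h\le w}U\Big\|_{L^p(I)}\le\frac{4c_I}\gamma\int\sum_{h\le2aw/\gamma}U\,d\mu .
\]
\item[(b)] Suppose also that $\G\le a\gamma$ on $I\times\operatorname{supp}\mu$, and let $\mathcal B\subset\Sigma$ be a Borel set. The inequality in (a) remains true if $\mathcal B$ is omitted on the right and at most $4a\,(\pi^*\mu)(\mathcal B)$ suitable points of each fiber are omitted on the left.
\item[(c)] Let $\Omega$ be the unit disc and $I\subset\{|z|\le\frac12\}$. Let $\E$ be holomorphic on $\Sigma$, $w\in\mathbb R$ and $\vartheta>0$. If $|\im\E|\le\vartheta|z|$ wherever $\re\E=w$, then
\[
\Big\|\sum_{\re\E\le w-3\vartheta}U\Big\|_{L^p(I)}\le C\sum_{\pi(y)=0,\ \re\E(y)\le w}U(y).
\]
\end{enumerate}
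\end{lemma}

\begin{proof}
We first show that, for any finite measure $\mathfrak a$ on $\Sigma$ and any $\gamma'>0$,
\begin{equation}\label{dom}
\Big\|\sum_{\G\mathfrak a\ge\gamma'}U\Big\|_{L^p(I)}\le\frac{c_I}{\gamma'}\int U\,d\mathfrak a .
\end{equation}
Let $f\ge0$ have norm one in the dual of $L^p(I)$, and let $\mathfrak n$ be the lift of $f|dt|$, restricted to $\{\G\mathfrak a\ge\gamma'\}$. Then $\G\mathfrak n\le c_I$, so $\G\mathfrak n\le(c_I/\gamma')\G\mathfrak a$ holds $\mathfrak n$-a.e., and hence everywhere. By the symmetry of $\G$, we get $\int U\,d\mathfrak n\le(c_I/\gamma')\int U\,d\mathfrak a$ when $U$ is a potential. Monotone convergence and duality give (\ref{dom}).

(a) Let $\mathfrak a$ be the restriction of $\pi^*\mu$ to $\{h\le2aw/\gamma\}$. The remaining part of $\pi^*\mu$ has potential at most $a$, which is at most $\gamma h/(2w)$ on a set carrying that part. Its potential is therefore at most $\gamma h/(2w)$ everywhere. So $\G\mathfrak a\ge\gamma/2$ at the points over $I$ with $h\le w$, and (\ref{dom}) applies.

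(b) Sum the potential of $(\pi^*\mu)|_{\mathcal B}$ over the fiber of a point of $I$. The result is at most $a\gamma\,(\pi^*\mu)(\mathcal B)$. Omit the points at which this potential exceeds $\gamma/4$. At the other points with $h\le w$, the restriction of $\mathfrak a$ to $\Sigma\setminus\mathcal B$ still has potential at least $\gamma/4$.

(c) Let $\mathfrak a$ be the counting measure, with multiplicities, of the points on the right side. On $\{\re\E<w\}$ put
\[
\psi\doteq\log\left|\frac{w-\E}{z\,(w-\E+\vartheta)}\right| .
\]
The poles of $\psi$ and $\G\mathfrak a$ cancel, so $\psi-\G\mathfrak a$ is harmonic there. Its upper limit is nonpositive as $|z|\to1$. By hypothesis the same is true where $\re\E=w$; at such points over $z=0$ the limit is $-\infty$. The maximum principle gives $\G\mathfrak a\ge\psi$. Finally, $\psi\ge\log\frac32$ if $|z|\le\frac12$ and $\re\E\le w-3\vartheta$.
\end{proof}

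The last lemma removes a single site, with no assumption on its surroundings.

\begin{lemma}\label{site}
Let $a\ge2$. Let $A$ be a self-adjoint matrix and $q$ an orthogonal projection, with $\|A\|\le a$ and $\|[A,q]\|\le1$. Let $A_0,A_1$ be the diagonal blocks of $A$ for $q=0,1$. Let $u$ have a density bounded by $a$, supported on an interval of length at most $2$ in $[-1,a]$. For all $\beta\ge1$ and $\sigma\in\mathbb R$,
\[
\|\F_\beta(A+uq,\sigma)\|_p\le a^{C\beta}\big(\F_\beta(A_0,\sigma)+\F_\beta(A_1,\sigma)\big).
\]
The same inequality holds with $\Xi_{2\beta}$ in place of $\F_\beta$.
\end{lemma}

\begin{proof}
Absorb the midpoint of the interval in $A$ and replace $a$ by $2a$. It suffices to bound the norm in $L^p[-1,1]$ for the family $A+sq$. The off-diagonal part of $A$ has norm at most one. This proves the assertion for $\Xi$, and also for $\F_\beta$ when $|\sigma|>4a$. Let $|\sigma|\le4a$.

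For complex $s$, each eigenvalue $E$ lies within distance one of the spectrum of $A_\eta+\eta s$, for $\eta=0$ or $1$. If $|s|>4a$ or $\im s>2$, this label $\eta$ is unique and locally constant. Put $E'\doteq E-\eta s$ and $\E\doteq E'_i+E'_j$. Let $U\doteq\log(Ca/|E_i-E_j-\sigma|)$ for pairs $i\ne j$ with equal labels, and $U\doteq\log(Ca)$ for all other pairs. We transport the sum of $U$ over $\{\re\E\le w\}$ in three moves.

First let $z\doteq4a/s$ range over the unit disc. By the Schur complement formula, $E'$ is within $4/|s|$ of the spectrum of $A_\eta$. The numbers $E'$ with label $\eta$ are the roots of a polynomial whose coefficients are holomorphic in $z$, and at $z=0$ this is the characteristic polynomial of $A_\eta$. Lemma \ref{harnack} (c), with $\vartheta=1$, takes us from $s=\infty$ to the average over $s\in i[8a,9a]$.

Next use Lemma \ref{harnack} (a) in the disc with diameter $i[\frac52,20a]$, with $I=i[3,4]$, $\gamma=c/a$ and $h=\re\ee^{\E/10}$. Since $|\im\E|\le2$, $h$ lies between $\frac12\ee^{\re\E/10}$ and $\ee^{\re\E/10}$.

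Finally, in the disc $|s|<5$, redefine $\E\doteq E_i+E_j$ and use $U=\log(Ca/|E_i-E_j-\sigma|)$ for all $i\ne j$. Over $i[3,4]$ this leaves $\re\E$ unchanged. It does not increase $U$ there, because eigenvalues with different labels have imaginary parts at least one apart. Now $|\im\E|\le10$, so $h=\re\ee^{\E/10}$ obeys the same two-sided bound. Lemma \ref{harnack} (a) takes us from $i[3,4]$ to $[-1,1]$.

Together, the three moves give
\[
\Big\|\sum_{E_i+E_j\le w}U\Big\|_{L^p[-1,1]}\le Ca\sum_{s=\infty,\ \E\le w+C\log a}U .
\]
Integrate against $\beta\ee^{-\beta w}dw$ over $\mathbb R$, and use $(\Xi_\beta(A_0)+\Xi_\beta(A_1))^2\le2\Xi_\beta(A_0)^2+2\Xi_\beta(A_1)^2$.
\end{proof}

\end{document}
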